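\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\Sph{\mathbb{S}^2}
\def\cM{\mathcal{M}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\ri{\mathrm{i}}
\def\tr{\operatorname{tr}}
\def\eps{\varepsilon}
\def\old{\mathrm{old}}
\def\new{\mathrm{new}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\begin{center}
{\large\bf Global action-angle description of the half-wave maps equation\\
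on the circle and growth of its Sobolev norms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A global spectral model is constructed for the half-wave maps equation on the circle.
The space of sphere-valued maps of vanishing mean oscillation, which contains the energy space, is
identified with the solutions of two rank-one constraints modulo unitary equivalence, and these
constraints are solved explicitly. The resulting coordinates are two interlacing sequences in $(-1,1)$
and one finite Blaschke product for each of their terms, all of which can be prescribed freely.
The flow rotates the Blaschke products uniformly, and for generic rational maps the coordinates are
canonical action-angle variables. The model is used to show that a generic smooth solution is global
and recurrent in $C^\infty$, and that along a sequence of times its $H^\sigma$ norms, $\sigma>1/2$,
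outgrow any prescribed rate of the form $\exp(t^{o(1)})$.
\end{abstract}

\tableofcontents

\section{Introduction}

Integrable systems of Calogero--Moser--Sutherland type have continuum limits, which are nonlocal
evolution equations carrying a Lax pair. We study the limit that comes from classical spin chains with
inverse square interaction \cite{ZS,LS,LSok}. This is the half-wave maps equation
\be
\partial_t u=u\times|D|u,\qquad u(t,\cdot)\colon\T=\R/2\pi\Z\to\Sph\subset\R^3,
\label{HWM}\ee
where $|D|$ multiplies the Fourier coefficient $\hat u_n$ by $|n|$. It is a quasilinear Hamiltonian
equation, critical with respect to its conserved energy $\sum_n|n||\hat u_n|^2$.

The Lax pair was found by G\'erard and Lenzmann \cite{GL18}, and rational solutions were investigated
in \cite{BKL,GL25}. The strongest results on the circle that we know are those of \cite{GL26}.
There, an explicit formula is used to extend the flow from rational data to the energy space
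$H^{1/2}(\T;\Sph)$. All solutions are shown to be almost periodic in $H^{1/2}$, and the rational ones
to be quasi-periodic and bounded in every Sobolev space. Two basic questions remain:\\
(a) Which spectra can the Lax operator have, and what are the action-angle variables?\\
(b) Are smooth solutions bounded in the Sobolev spaces above the energy space?\\
The counterpart of (a) has been settled for the cubic Szeg\H{o} equation \cite{GG12,GG17}, the
Benjamin--Ono equation \cite{GK} and the defocusing Calogero--Sutherland derivative NLS equation
\cite{Bad}. To our knowledge both questions were open for (\ref{HWM}), and no unbounded solution was
known. The purpose of this paper is to answer them.

We follow the method by which Feh\'er and Marshall \cite{FM} obtained a global description of a dual
pair of many-body systems; it has its roots in \cite{KKS,R88}. The phase space is viewed as the set of
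solutions of a constraint modulo gauge transformations, and two gauge choices give two models of it.
In the gauge where the Lax matrix is diagonal, the constraint has a rank-one inhomogeneity and is solved
by a Cauchy matrix. The moduli of the components of the rank-one term are then functions of the
eigenvalues, their positivity determines the range of the actions, and their phases are the angles.
The dynamics in one model can be read off from the other.

The Lax operator of (\ref{HWM}) is a block Toeplitz operator, and its commutator with the shift has
rank two. Our starting point is to take a square root of the shift. This produces a second Lax operator
and two constraints of rank one, to which the above method applies.

Let us describe the outcome. A map $u$ of vanishing mean oscillation is encoded by two interlacing sets
$\Lambda_0,\Lambda_1\subset(-1,1)$, which may accumulate only at $\pm1$, and by a finite Blaschke product
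$\Psi_s$ for each $s\in\Lambda_0\cup\Lambda_1$. All such data occur. The flow fixes the two sets and acts by
\be
\Psi_s(z)\mapsto e^{\ri st}\Psi_s(e^{\ri st}z)\quad(s\in\Lambda_0),\qquad
\Psi_s(z)\mapsto \Psi_s(e^{\ri st}z)\quad(s\in\Lambda_1).
\label{flow}\ee
For a generic rational map the sets are finite, the $\Psi_s=e^{\ri\theta_s}$ are constants, and the
symplectic form is $\sum_s d\theta_s\wedge ds$.

The answer to (b) is negative. Let $\Omega\colon[0,\infty)\to(0,\infty)$ be any function such that
\be
\Omega(t)=O(\exp(t^\eta))\quad\hbox{as } t\to\infty,\quad\hbox{for every }\eta>0.
\label{Omega}\ee
For instance, $\Omega(t)$ could be $\exp(\log^{100}(2+t))$. We prove that the initial data in a dense
$G_\delta$ subset of $C^\infty(\T;\Sph)$ give global smooth solutions with
\be
\limsup_{t\to\infty}\frac{\|u(t)\|_{H^\sigma}}{\Omega(t)}=\infty,\qquad
\liminf_{t\to\infty}\|u(t)-u(0)\|_{H^\sigma}=0,\qquad\forall\sigma>\tfrac12 .
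\label{growth}\ee

The closest precedent is the work of G\'erard and Grellier \cite{GG17} on the Szeg\H{o} equation.
They encode a Hankel operator by interlacing singular values and Blaschke products, and obtain generic
superpolynomial growth by letting singular values coalesce. The form of our data and this mechanism
of growth are modelled on their work. The use of Baire's theorem for such a purpose also appears in
\cite{Hani}. Solving an inverse problem by constructing an isometry and proving that it is a shift is an
approach familiar from \cite{MPT,GPT}, and our Lemma \ref{pure} is a variant of the stability principle
of \cite{GL26}. The Szeg\H{o} theory does not apply directly here, since the symbol is a matrix subject
to a nonlinear pointwise condition. The new ingredients are the second Lax operator, the identity of
Lemma \ref{det} that expresses this condition, and the cluster construction of Section 5.

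The paper is organized as follows. Section 2 presents the phase space as a quotient and defines the flow
on it. In Section 3 we solve the constraints. This gives our first main result, Theorem \ref{main},
which is the bijection between maps and spectral data. Section 4 treats the flow, the inverse map and
the symplectic form in the new model, completing the answer to (a). Our second main result,
Theorem \ref{turb}, contains (\ref{growth}) and is proved in Section 5. Section 6 lists some open
problems, and an appendix supplies a routine stability estimate.

\section{Preparations}

We write $z=e^{\ri x}$, and integrals over $\T$ are taken with respect to $dx/2\pi$.
Inner products are linear in the first argument. The index $i$ always runs over $\Z/2\Z$.

\subsection{The phase space and two Lax operators}

With a measurable map $u\colon\T\to\Sph$ we associate the Hermitian matrix function
\be
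U=\begin{pmatrix}u_3&u_1-\ri u_2\\ u_1+\ri u_2&-u_3\end{pmatrix}=\sum_{n\in\Z}U_nz^n,
\qquad U^2=1,\quad \tr U=0 .
\ee
Equation (\ref{HWM}) then reads $\partial_tU=-\frac{\ri}{2}[U,|D|U]$.
Let $H$ be the Hardy space of $\C^2$-valued functions and $\Pi$ the orthogonal projection of $L^2$ onto it.
Let $E\colon\C^2\to H$ be the inclusion of the constants. The Toeplitz operator $T_Uf=\Pi(Uf)$ is a
self-adjoint contraction on $H$, and $U^2=1$ gives
\be
\la(1-T_U^2)f,f\ra=\|(1-\Pi)(Uf)\|^2,\qquad \tr(1-T_U^2)=\sum_{n\in\Z}|n||\hat u_n|^2 .
\label{hankel}\ee
By the theorems of Hartman and Kronecker on Hankel operators \cite{Pel}, $1-T_U^2$ is compact if and only if
$U$ has vanishing mean oscillation, and it has finite rank if and only if $U$ is a rational function of $z$.
Our phase space is
\be
\cM:=\mathrm{VMO}(\T;\Sph).
\ee
It contains the energy space and all continuous maps.

Consider the unitary matrix function
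\be
\Sigma(z)=\begin{pmatrix}0&z\\1&0\end{pmatrix},\qquad \Sigma(z)^2=z .
\ee
Multiplication by it is an isometry $\Sigma$ of $H$, and the vectors $\chi_n:=\Sigma^n\chi_0$, $n\geq0$, with
$\chi_0=(1,0)^T$, form an orthonormal basis. We put
\be
T_0:=T_U,\qquad T_1:=\Sigma^*T_0\Sigma=T_{U'},\qquad U'(z):=\Sigma(z)^*U(z)\Sigma(z).
\label{T01}\ee
The matrix $U'$ corresponds to a map $u'\in\cM$, obtained from $u$ by an $x$-dependent rotation.
Since $T_0$ is a Toeplitz operator, we also have $\Sigma^*T_1\Sigma=T_0$.
The numbers $\tau_i(n):=\la T_i\chi_0,\chi_n\ra$, $n\geq 0$, determine $u$. Indeed,
\be
U_n=\begin{pmatrix}\tau_0(2n)&\tau_1(2n-1)\\ \tau_0(2n+1)&\tau_1(2n)\end{pmatrix},\qquad n\geq0,
\label{tau}\ee
with the convention that $\tau_1(-1)$ is the complex conjugate of $\tau_0(1)$.

\begin{lemma}\label{det}
For non-real $\lambda$, the functions $F_i(\lambda)=\la(T_i-\lambda)^{-1}\chi_0,\chi_0\ra$ satisfy
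\be
F_0(\lambda)F_1(\lambda)=\frac{1}{\lambda^2-1}.
\label{C2}\ee
\end{lemma}

\begin{proof}
The $2\times2$ matrix function $Y=(T_0-\lambda)^{-1}E$ has entries in the Hardy space, and
$(U-\lambda)Y=1+Y_-$, where $Y_-\in L^2$ has only negative frequencies. Taking determinants gives
\[
(\lambda^2-1)\det Y=\det(1+Y_-).
\]
The mean of the left side is $(\lambda^2-1)\det M$, with $M=E^*(T_0-\lambda)^{-1}E$, and the mean of the right
side is $1$. Now $M_{11}=F_0$. Moreover, $\Sigma$ identifies $T_1$ with the compression of $T_0$ to
$\chi_0^\perp$, so the formula for the resolvent of a compression gives $F_1=M_{22}-M_{21}M_{12}/M_{11}$.
Hence $\det M=F_0F_1$.
\end{proof}

\subsection{The constraints}

We now keep the relations just found and forget how the operators were realized.

\begin{definition}
A \emph{cycle} consists of two Hilbert spaces $H_i$, unit vectors $e_i\in H_i$, self-adjoint contractions
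$T_i$ on $H_i$ with $1-T_i^2$ compact, and isometries $\Sigma_i\colon H_i\to H_{i+1}$. They are required to obey
\be
\Sigma_iH_i=e_{i+1}^\perp,\qquad \Sigma_i^*T_{i+1}\Sigma_i=T_i,
\label{C1}\ee
and the functions $F_i(\lambda)=\la(T_i-\lambda)^{-1}e_i,e_i\ra$ must satisfy (\ref{C2}).
We set $S:=\Sigma_1\Sigma_0$ and call the cycle \emph{pure} if $\bigcap_nS^nH_0=0$.
Two cycles are \emph{gauge equivalent} if a pair of unitary maps carries one into the other.
\end{definition}

Given the first relation in (\ref{C1}), the second is equivalent to the rank-one constraint
\be
T_{i+1}\Sigma_i-\Sigma_iT_i=\la\,\cdot\,,g_i\ra\,e_{i+1},\qquad g_i:=\Sigma_i^*T_{i+1}e_{i+1}.
\label{rankone}\ee
Purity is unaffected by interchanging the indices $0$ and $1$, because $\Sigma_1(\Sigma_0\Sigma_1)^n=S^n\Sigma_1$
and $\Sigma_0S^n=(\Sigma_0\Sigma_1)^n\Sigma_0$. Each $T_i$ has an orthonormal basis of eigenvectors. Its
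eigenvalues in $(-1,1)$ have finite multiplicity and can accumulate only at $\pm1$.

\begin{proposition}\label{quot}
Assign to $u\in\cM$ the cycle with $H_i=H$, $e_i=\chi_0$, $\Sigma_i=\Sigma$ and $T_i$ as in (\ref{T01}).
This gives a bijection between $\cM$ and the set of gauge equivalence classes of pure cycles.
\end{proposition}

\begin{proof}
By Lemma \ref{det} we do obtain a cycle, and it is pure since $S=z$. The numbers $\tau_i(n)$ are gauge
invariant, so the map is injective.

Take any pure cycle. The kernel of $S^*$ is spanned by $e_0$ and $\Sigma_1e_1$. By the Wold decomposition we may
identify $H_0$ with $H$ so that $S=z$, $e_0=\chi_0$ and $\Sigma_1e_1=\chi_1$. We then identify $H_1$ with $H$ by
the unitary map $\Sigma^*\Sigma_1$. After this, $\Sigma_i=\Sigma$ and $e_i=\chi_0$. The relation $S^*T_0S=T_0$ says
that $T_0=T_U$ for a bounded Hermitian matrix function $U$.

For $f\in H$ the vectors $S^nf$ tend weakly to zero, and $1-T_0^2$ is compact. Therefore
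\[
\|Uf\|=\lim_{n\to\infty}\|T_0S^nf\|=\|f\|,
\]
which means that $U^2=1$. By Hartman's theorem $U$ has vanishing mean oscillation. The function $\tr U$ takes
values in $\{0,\pm2\}$, and an integer-valued VMO function on the circle is constant \cite{BN}. Its mean is
$\la T_0e_0,e_0\ra+\la T_1e_1,e_1\ra$, which is the coefficient of $\lambda^{-3}$ in the expansion of $F_0F_1$ at
infinity. This vanishes by (\ref{C2}). Thus $\tr U=0$, and $U$ comes from an element of $\cM$.
\end{proof}

Purity can be tested on one eigenspace at a time.

\begin{lemma}\label{pure}
A cycle fails to be pure if and only if some eigenspace of $T_0$ contains a closed subspace $X\neq0$ with $SX=X$.
\end{lemma}

\begin{proof}
Such an $X$ lies in $Z:=\bigcap_nS^nH_0$, which proves one direction. For the other, assume $Z\neq0$ and recall that
$S$ is unitary on $Z$. Put $K=1-T_0^2$ and $B=(1-SS^*)T_0S$. From $S^*T_0S=T_0$ we get
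\be
T_0S=ST_0+B,\qquad S^*KS=K-B^*B .
\ee
For $h\in Z$, the non-negative numbers $a_n=\la KS^nh,S^nh\ra$, $n\in\Z$, therefore satisfy
$a_n-a_{n+1}=\|BS^nh\|^2$.

If $h$ is an eigenvector of $S$, then $a_n$ is constant, so $Bh=0$. Suppose that $h$ lies in the continuous spectral
subspace of $S|_Z$. Since $K$ is compact, Wiener's theorem \cite{RS} says that the Ces\`aro means of
$a_{-1},a_{-2},\dots$ tend to zero. By monotonicity all $a_n$ vanish, and again $Bh=0$.

Hence $T_0S=ST_0$ on $Z$. Writing $h\in Z$ as $S^nh_n$ with $h_n\in Z$, we obtain $T_0h=S^nT_0h_n$ for all $n$.
So $Z$ is invariant under $T_0$, and $T_0|_Z$ commutes with the unitary operator $S|_Z$. As $T_0$ has pure point
spectrum, $T_0|_Z$ has a non-zero eigenspace, and we take this to be $X$.
\end{proof}

\subsection{The flow}

Let $\varphi$ be a bounded real function on the spectrum of $T_0$. The replacement
\be
\Sigma_0\mapsto\Sigma_0e^{\ri t\varphi(T_0)},
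\label{free}\ee
with everything else unchanged, sends cycles to cycles. It multiplies $S$ by a scalar on each eigenspace of $T_0$,
so by Lemma \ref{pure} it preserves purity. It thus defines a one-parameter group of bijections of $\cM$.
Since $U_n=E^*S^{*n}T_0E$ for $n\geq0$, this group acts by
\be
U_n(t)=E^*\bigl(e^{-\ri t\varphi(T_0)}S^*\bigr)^nT_0E,\qquad
\dot U_n(0)=-\ri\sum_{j=1}^nE^*S^{*(n-j)}\varphi(T_0)S^{*j}T_0E .
\label{explicit}\ee

\begin{proposition}\label{solves}
For $\varphi(s)=s$, every orbit of (\ref{free}) satisfies
\be
\dot U_n=-\ri\sum_{l\geq1}\min(l,n)\,U_{n-l}U_l,\qquad n\geq0 .
\label{weak}\ee
For smooth maps this system is equivalent to (\ref{HWM}).
\end{proposition}

\begin{proof}
By the group property it suffices to consider $t=0$. We have $S^{*j}T_0E=\sum_{l\geq j}U_lz^{l-j}$, so the $j$th term
of the sum in (\ref{explicit}) is $\sum_{l\geq j}U_{n-l}U_l$. Summation over $j$ gives (\ref{weak}).
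On the other hand, the $n$th Fourier coefficient of $[U,|D|U]$ is $\sum_l(|l|-|n-l|)U_{n-l}U_l$. For $n\geq0$ the
weight equals $2\min(\max(l,0),n)-n$. The term $-n$ contributes nothing, since $U^2=1$.
\end{proof}

From now on, $u(t)$ denotes this flow with $\varphi(s)=s$.

\begin{remark}\label{cont}
In this case (\ref{explicit}) is the explicit formula of \cite{GL26}. If initial data converge in $L^2$, then their
Toeplitz operators converge strongly, and so each $U_n(t)$ converges. Smooth solutions are unique by (\ref{A2}), and we
shall see that the orbits of rational maps are smooth. Hence on $H^{1/2}$ our flow is the one obtained in \cite{GL26}
by extension from rational data. The formula also shows that the flow commutes with constant rotations of $\Sph$.
\end{remark}

\section{Solution of the constraints}

The model $\cM$ corresponds to the gauge in which the $\Sigma_i$ take a standard form. We now diagonalize the $T_i$
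instead. The following set will be the second model.

\begin{definition}
Let $\hat\cM$ be the set of pairs $(\xi,\Psi)$ of the following kind. The function $\xi\colon(-1,1)\to\{0,1\}$ is
right-continuous, and its set of jumps $\Lambda$ has no accumulation point in $(-1,1)$. The family
$\Psi=(\Psi_s)_{s\in\Lambda}$ consists of finite Blaschke products, of degrees $d_s\geq0$; degree zero means a
unimodular constant. We write $\xi_0=\xi$ and $\xi_1=1-\xi$, and let $\Lambda_i$ be the set of points where $\xi_i$
jumps from $0$ to $1$.
\end{definition}

The sets $\Lambda_0$ and $\Lambda_1$ interlace, and they determine $\xi$ unless both are empty. We abbreviate
\be
\rho(\lambda):=1-\lambda^2 .
\ee
First we find the range of the eigenvalues and the moduli of the components of the vectors $e_i$.

\begin{lemma}\label{moduli}
For every cycle there is a unique $\xi$ as above such that
\be
F_i(\lambda)=\frac1{1-\lambda}\exp\int_{-1}^1\frac{\xi_i(y)\,dy}{y-\lambda}.
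\label{F}\ee
Conversely, for every $\xi$ the functions (\ref{F}) satisfy (\ref{C2}) and have the form $\int(y-\lambda)^{-1}d\nu_i(y)$,
with purely atomic probability measures $\nu_i$ on $[-1,1]$. The atoms of $\nu_i$ in $(-1,1)$ are the points of
$\Lambda_i$. Each of $\pm1$ is an atom of at most one of the two measures.
\end{lemma}

\begin{proof}
For a cycle, $F_0$ maps the upper half-plane into itself, is meromorphic away from $\pm1$, and is real on the real axis.
Its real zeros and poles are simple. It is positive on $(-\infty,-1)$ and negative on $(1,\infty)$. Let $\xi$ be the
right-continuous indicator function of the set where $F_0<0$ in $(-1,1)$. The arguments of the two sides of (\ref{F}),
for $i=0$, are bounded harmonic functions in the upper half-plane with the same boundary values. So the two sides
differ by a positive factor, which is $1$ since both behave as $-1/\lambda$ at infinity. The product of the two
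expressions (\ref{F}) is $1/(\lambda^2-1)$, so the case $i=1$ follows from (\ref{C2}).

For the converse, the argument of (\ref{F}) lies in $(0,\pi)$ on the upper half-plane, and $F_i\sim-1/\lambda$. Hence
$F_i$ is the Cauchy transform of a probability measure. It is real and meromorphic on $\R\setminus\{\pm1\}$, with poles
precisely at $\Lambda_i$. A common atom at $\pm1$ would force a second order singularity of $F_0F_1$ there.
\end{proof}

If $s$ is an atom of $\nu_i$, we denote its mass by $w_s$ and let $p_s\in L^2(\nu_i)$ be the indicator function of
$\{s\}$ divided by $\sqrt{w_s}$. The $w_s$ are residues of (\ref{F}), so they depend on $\xi$ alone. The next lemma
supplies the Cauchy matrix that solves (\ref{rankone}).

\begin{lemma}\label{cauchy}
The functions
\be
q_s(y):=\frac{\sqrt{\rho(s)w_s}}{y-s},\qquad s\in\Lambda_i,
\label{q}\ee
form an orthonormal basis of the subspace $1^\perp\subset L^2(\nu_{i+1})$. The compression to $1^\perp$ of
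multiplication by $y$ has $q_s$ as an eigenvector with eigenvalue $s$.
\end{lemma}

\begin{proof}
Let $T'$ be the compression. As $1-T'^2$ is compact, $T'$ has an orthonormal basis of eigenvectors. An eigenvector $h$
with eigenvalue $s$ is a solution of $(y-s)h=c$ and $\int h\,d\nu_{i+1}=0$, with a constant $c$. If $c=0$, these
equations give $h=0$. Hence $s$ is not an atom of $\nu_{i+1}$, and $h=c/(y-s)$. The vanishing of the integral excludes
$s=\pm1$. For $s\in(-1,1)$ it says that $F_{i+1}(s)=0$, that is, $s\in\Lambda_i$. Conversely, every $s\in\Lambda_i$
gives such an eigenvector. Finally, $F_{i+1}=-1/(\rho F_i)$ implies
\be
\int\frac{d\nu_{i+1}(y)}{(y-s)^2}=F_{i+1}'(s)=\frac1{\rho(s)w_s}.
\label{norm}\ee
\end{proof}

To describe the phases we use a classical fact about unitary colligations \cite{Br}. Suppose that
\be
\cU=\begin{pmatrix}a&b\\c&A\end{pmatrix}\ \hbox{is unitary on }\C\oplus\C^d,\qquad
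\Psi(z):=a+z\,b(1-zA)^{-1}c,
\label{coll}\ee
and that $A$ has no eigenvalue of modulus one. Then $\Psi$ is a Blaschke product of degree $d$. Every finite Blaschke
product arises in this way, and it determines $\cU$ up to a unitary change of basis in $\C^d$.

Given $(\xi,\Psi)\in\hat\cM$, choose for each $s\in\Lambda$ a matrix $\cU_s$ on $\C\oplus W_s$, $W_s=\C^{d_s}$, that
realizes $\Psi_s$. We construct a \emph{normal form} cycle. Start from the spaces
$L^2(\nu_i)\oplus\bigoplus_{s\in\Lambda}W_s$. Let $e_i=1\in L^2(\nu_i)$, and let $T_i$ act as multiplication by $y$ on
$L^2(\nu_i)$ and by $s$ on $W_s$. The spaces are completed to $H_i$, and the maps $\Sigma_i$ are defined, by two rules.

\smallskip\noindent
(N1) For $s\in\Lambda_i$, the map $\Sigma_i$ sends $\C p_s\oplus W_s$ onto $\C q_s\oplus W_s$ by the matrix $\cU_s$.
The map $\Sigma_{i+1}$ is the identity on $W_s$.

\smallskip\noindent
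(N2) If $s=\pm1$ is an atom of $\nu_i$, then we enlarge $\ker(T_i-s)$ and $\ker(T_{i+1}-s)$ to two copies of
$\ell^2(\Z_{\geq0})$, with $p_s$ as the first basis vector of the former. On these copies $\Sigma_i$ is the identity
and $\Sigma_{i+1}$ is the unilateral shift.

\smallskip
The following theorem answers the first half of question (a).

\begin{theorem}\label{main}
Every normal form cycle is a pure cycle, and every pure cycle is gauge equivalent to the normal form of exactly one
$(\xi,\Psi)\in\hat\cM$. Together with Proposition \ref{quot}, this gives a bijection
\be
\cR\colon\cM\to\hat\cM .
\ee
If $\cR(u)=(\xi,\Psi)$, then
\be
\sum_{n\in\Z}|n||\hat u_n|^2=\sum_{s\in\Lambda_0}(d_s+1)(1-s^2)+\sum_{s\in\Lambda_1}d_s(1-s^2).
\label{energy}\ee
In particular, $u\in H^{1/2}$ if and only if this sum is finite. The map $u$ is rational if and only if $\Lambda$ is finite.
\end{theorem}

\begin{proof}
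Take a pure cycle, with $\xi$ and $\nu_i$ as in Lemma \ref{moduli}. The spectral theorem gives
\[
H_i=L^2(\nu_i)\oplus\bigoplus_sW_i(s),\qquad W_i(s):=\ker(T_i-s)\cap e_i^\perp ,
\]
where $L^2(\nu_i)$ is the cyclic subspace of $e_i=1$. The relations (\ref{C1}) say precisely that $\Sigma_i$ is a unitary
equivalence between $T_i$ and the compression of $T_{i+1}$ to $e_{i+1}^\perp$. By Lemma \ref{cauchy}, they amount to the
requirement that, for every $s$,
\be
\Sigma_i\ \hbox{maps}\ \ker(T_i-s)\ \hbox{unitarily onto}\
\begin{cases}\C q_s\oplus W_{i+1}(s)&\hbox{if } s\in\Lambda_i,\\ W_{i+1}(s)&\hbox{otherwise.}\end{cases}
\label{blocks}\ee
Here $\ker(T_i-s)$ equals $\C p_s\oplus W_i(s)$ if $s$ is an atom of $\nu_i$, and $W_i(s)$ if it is not. There are three cases.

If $s$ is an atom of neither measure, then $SW_0(s)=W_0(s)$. By purity, $W_0(s)$ and $W_1(s)$ are zero.

If $s=\pm1$ is an atom of $\nu_i$, then $\Sigma_{i+1}\Sigma_i$ is an isometry of $\ker(T_i-s)$ whose range is the
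orthogonal complement of $p_s$. By purity it is the unilateral shift with first basis vector $p_s$. Transporting its basis
to $\ker(T_{i+1}-s)$ by $\Sigma_i$, we arrive at (N2).

If $s\in\Lambda_i$, we use $\Sigma_{i+1}$ to identify the finite-dimensional spaces $W_{i+1}(s)$ and $W_i(s)$, and call
them $W_s$. Then $\Sigma_i$ is given by a unitary matrix $\cU_s$, as in (N1). An eigenvector of its block $A$ with a
unimodular eigenvalue would be annihilated by $b$. It would then be an eigenvector of $\Sigma_{i+1}\Sigma_i$, contradicting
purity. So $\cU_s$ defines a Blaschke product $\Psi_s$.

The cycle is now in normal form. The vectors $p_s$ and $q_s$ were defined without any choice, so $(\xi,\Psi)$ is gauge
invariant. By the uniqueness in (\ref{coll}), it determines the cycle up to gauge equivalence.

Conversely, consider the normal form of an arbitrary $(\xi,\Psi)\in\hat\cM$. The operators $1-T_i^2$ are compact, (\ref{C2})
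holds by Lemma \ref{moduli}, and (\ref{blocks}) holds by construction. So it is a cycle. To apply Lemma \ref{pure}, suppose
that $X\subset\ker(T_0-s)$ is closed and $SX=X$. If $s=\pm1$, then $S$ acts on $\ker(T_0-s)$ as a unilateral shift, whence
$X=0$. If $s\in\Lambda$, then $X\subset W_s$, because the range of $S$ is orthogonal to $e_0$. By (N1), the compression of
$S$ to $W_s$ is the block $A$ of $\cU_s$. A non-zero $X$ would therefore provide a unimodular eigenvalue of $A$. Hence the
cycle is pure.

The eigenvalue $s$ of $T_0$ has multiplicity $d_s+1$ for $s\in\Lambda_0$, and $d_s$ for $s\in\Lambda_1$. The remaining
assertions follow from (\ref{hankel}) and Kronecker's theorem.
\end{proof}

\section{The global model $\hat\cM$ and its consequences}

\subsection{The flow and the inverse map}

\begin{theorem}\label{linear}
In the model $\hat\cM$, the half-wave maps flow fixes $\xi$ and acts on $\Psi$ by (\ref{flow}).
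\end{theorem}

\begin{proof}
The flow changes neither $T_i$ nor $e_i$, so it fixes $\xi$. It multiplies $\Sigma_0$ by $e^{\ri st}$ on $\ker(T_0-s)$. For
$s\in\Lambda_0$, this multiplies $\cU_s$ by $e^{\ri st}$. For $s\in\Lambda_1$, it changes the identification of $W_0(s)$ with
$W_1(s)$, and this multiplies the blocks $c$ and $A$ by $e^{\ri st}$. Substitution into (\ref{coll}) gives (\ref{flow}).
\end{proof}

We next write down $\cR^{-1}$. Let $\cK_i\subset H_i$ be the orthogonal complement of $\ker(1-T_i^2)$, and put
$\cK=\cK_0\oplus\cK_1$. This space is spanned by the vectors $p_s$ and two copies of each $W_s$, $s\in\Lambda$.
By (N2), $\Sigma_i^*$ maps $\cK_{i+1}$ into $\cK_i$. Let $\Gamma$ be the contraction on $\cK$ formed by these two maps.
Its adjoint is the compression of $\Sigma_0\oplus\Sigma_1$ to $\cK$. By (N1), the matrix of $\Gamma^*$ is assembled from the
$\cU_s$ and the Cauchy matrices
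\be
C(s,s'):=\la q_s,p_{s'}\ra=\frac{\sqrt{\rho(s)w_sw_{s'}}}{s'-s},\qquad s\in\Lambda_i,\quad s'\in\Lambda_{i+1}.
\label{Css}\ee

\begin{proposition}\label{inverse}
The map $u=\cR^{-1}(\xi,\Psi)$ is given by (\ref{tau}), with
\be
\tau_i(0)=1-\int_{-1}^1\xi_i(y)\,dy,\qquad \tau_i(n)=\la\Gamma^{n-1}g_{i+1},\kappa\ra\quad(n\geq1),
\label{rec}\ee
where
\be
g_i=\sum_{s\in\Lambda_i}\sqrt{\rho(s)w_s}\;\Sigma_i^*q_s,\qquad \kappa=\sum_{s\in\Lambda}\sqrt{w_s}\,p_s .
\label{gk}\ee
If $\Lambda$ is finite, then $\Gamma$ is a finite matrix with spectral radius less than one.
\end{proposition}

\begin{proof}
The value of $\tau_i(0)$ comes from expanding (\ref{F}) at infinity. The vector $T_{i+1}e_{i+1}$ is the function
$y\in L^2(\nu_{i+1})$, and $\la y,q_s\ra=\sqrt{\rho(s)w_s}$ because $F_{i+1}(s)=0$. So the vector $g_i$ of (\ref{rankone}) is
given by (\ref{gk}), and it lies in $\cK_i$. The vector $\kappa$ is the projection of $e_0\oplus e_1$ onto $\cK$. Now (\ref{rec})
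is the identity $\tau_i(n)=\la\Sigma^{*(n-1)}\Sigma^*T_i\chi_0,\chi_0\ra$. Purity implies that $\Gamma^n\to0$ strongly, which
proves the last claim.
\end{proof}

For example, if $\Lambda=\Lambda_0=\{s\}$ and $\Psi_s=e^{\ri\theta}$, then $u_3=s$ and
$u_1-\ri u_2=\sqrt{1-s^2}\,e^{\ri(x-\theta)}$. With $\theta=st$ this is a travelling wave of speed $s$.

\begin{remark}\label{quasi}
Let $u$ be rational. Replace $e^{\ri st}$ in (\ref{flow}) by independent phases, one for each $s\in\Lambda$. The matrix $\Gamma$
depends continuously on these phases, so its spectral radius is uniformly less than one. By (\ref{rec}) we obtain a continuous
map from a torus into $C^\infty(\T;\Sph)$, and $u(t)$ is the image of a linear flow on that torus. This recovers the
quasi-periodicity proved in \cite{GL26}. In particular, rational solutions are smooth and recurrent in $C^\infty$.
\end{remark}

\subsection{Darboux coordinates}

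The symplectic form of (\ref{HWM}) is $\omega_u(X,Y)=\int_\T u\cdot(X\times Y)$. We call spectral data \emph{simple} if $\Lambda$
is finite and each $\Psi_s=e^{\ri\theta_s}$ is constant. Fix the number of points of $\Lambda$ and the value of $\xi$ near $-1$.
The simple data are then parametrized by an open simplex times a torus. By Proposition \ref{inverse}, $u$ depends smoothly on
these parameters, as an element of any $C^\ell$.

For a rational map $u$, the eigenspace of $U$ for the eigenvalue $1$ is spanned by a pair of coprime polynomials $(P_1,P_2)$.
We call $N=\max(\deg P_1,\deg P_2)$ the degree of $u$. The maps of degree $N$ form the complement $\cM_N$ of the resultant
hypersurface in $\C P^{2N+1}$; for $N=0$ nothing is removed.

\begin{theorem}\label{darboux}
On each family of simple data, the pull-back of $\omega$ is
\be
\sum_{s\in\Lambda}d\theta_s\wedge ds ,
\label{dar}\ee
and the flow is $\dot\theta_s=s$ for $s\in\Lambda_0$ and $\dot\theta_s=0$ for $s\in\Lambda_1$. The family with $|\Lambda_0|=N$ and
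$|\Lambda_1|=N+1$ parametrizes a dense open subset of $\cM_N$.
\end{theorem}

\begin{proof}
The equations of motion are a special case of Theorem \ref{linear}. Let $s\in\Lambda_0$, and let $f\in H$ be the normalized
eigenfunction of $T_0$ for the simple eigenvalue $s$. Then $Uf=sf+h$, where $h$ has only negative frequencies. The vector field
$\partial/\partial\theta_s$ generates (\ref{free}), with $\varphi(T_0)$ the projection onto $f$. By (\ref{explicit}),
\[
\frac{\partial U_n}{\partial\theta_s}=-\ri\sum_{j=1}^n\hat f_{n-j}\,(\hat h_{-j})^*,\qquad n\geq0 .
\]
This is the $n$th Fourier coefficient of $-\ri fh^*$, a function with only positive frequencies. Hence
\[
\frac{\partial U}{\partial\theta_s}=\ri(hf^*-fh^*)=\ri[U,ff^*].
\]
Let $\mathbf r$ be the real vector with components $f^*\sigma_af$, where the $\sigma_a$ are the Pauli matrices. The last equation
says that $\partial u/\partial\theta_s=\mathbf r\times u$. For any tangent vector $Y$, first order perturbation theory now gives
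\be
\omega(\mathbf r\times u,Y)=\int_\T\mathbf r\cdot Y=ds(Y).
\ee
The same relation between $\partial/\partial\theta_s$ and $ds$ holds for $s\in\Lambda_1$. Indeed, the map $u\mapsto u'$ of (\ref{T01})
preserves $\omega$ and interchanges the two indices.

The difference between the pull-back of $\omega$ and (\ref{dar}) is thus a closed form annihilated by all
$\partial/\partial\theta_s$. It involves only the differentials $ds$, with coefficients independent of the angles. When all angles
are zero, the numbers (\ref{rec}) are real, so $u_1$ and $u_3$ are even in $x$ and $u_2$ is odd. Then
$u\cdot(\partial_su\times\partial_{s'}u)$ is odd and has mean zero. Hence the difference vanishes.

It remains to prove the last claim. For $u\in\cM_N$, put $P_a^\sharp(z)=z^N\overline{P_a(1/\bar z)}$. Since
$\ker(T_0\mp1)=\{f\in H\mid Uf=\pm f\}$, coprimality gives
\be
\ker(1-T_0^2)=\begin{pmatrix}P_1&-P_2^\sharp\\ P_2&P_1^\sharp\end{pmatrix}H .
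\label{kernel}\ee
On the circle, the determinant of this matrix is $z^N(|P_1|^2+|P_2|^2)$. It has winding number $N$, so $\dim\cK_0=N$. The map $u'$
corresponds to the pair $(zP_2,P_1)$. Therefore $\dim\cK_1=N+1$ precisely on the connected dense open subset of $\cM_N$ where
$P_1(0)\neq0$ and $\deg P_2=N$.

On that subset the ranks of $1-T_i^2$ are constant, so the resultant of the characteristic polynomials of $T_0|_{\cK_0}$ and
$T_1|_{\cK_1}$ is a real-analytic function. It is non-zero exactly when all $d_s$ are zero. It does not vanish identically, because
Theorem \ref{main} provides simple data with $|\Lambda_0|=N$ and $|\Lambda_1|=N+1$. The complement of its zero set is therefore
dense and open.
\end{proof}

\section{Growth of Sobolev norms}

We now use $\hat\cM$ to construct solutions that concentrate. For $0<\alpha\leq1$, let $[u]_\alpha$ be the supremum of
$|u(z)-u(z')|/|z-z'|^\alpha$ over $z\neq z'$ on the circle. The following lemma bounds this seminorm from below in gauge
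invariant terms.

\begin{lemma}\label{holder}
For H\"older continuous $u$, a unit vector $h\in H_0$ and $|z_0|=1$, we have
\be
\la(1-T_0^2)h,h\ra^{1/2}\leq[u]_\alpha\,\|Sh-z_0h\|^\alpha .
\ee
\end{lemma}

\begin{proof}
By (\ref{hankel}), the left side equals $\|(1-\Pi)((U-U(z_0))h)\|$. This is at most $[u]_\alpha\|\,|z-z_0|^\alpha h\|$, and
H\"older's inequality finishes the proof.
\end{proof}

We shall add to given data a narrow cluster of eigenvalues near $1$. If the angles in the cluster are evenly spread, the map
hardly changes. The flow later makes these angles equal, and at that moment $S$ has a very accurate approximate eigenvector.

\begin{proposition}\label{cluster}
Let $u_\old$ be a rational map and $\ell\geq1$ an integer. There are rational maps $u^{(m)}$ that converge to $u_\old$ in
$C^\ell$ as $m\to\infty$ and have the following property. For each $\alpha\in(0,1]$ and all large $m$,
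\be
[u^{(m)}(t_m)]_\alpha\geq e^m,\qquad t_m:=2\pi m^{8\ell+16}.
\ee
\end{proposition}

\begin{proof}
Below, $m$ is large, and all constants depend only on $u_\old$ and $\ell$.

\smallskip\noindent\emph{Step 1: the new data.}
By (\ref{kernel}), $\ker(T_0-1)$ contains a function that does not vanish at $z=0$. After a constant rotation of the sphere, this
function is not orthogonal to $\chi_0$, and so $1$ is an atom of $\nu_0^\old$. Then $\xi^\old=0$ near $1$, and
\[
G(\lambda):=(1-\lambda)F_0^\old(\lambda)
\]
is holomorphic near $1$, with $G(1)>0$. Set
\be
\eps:=m^{-4\ell-8},\qquad v_k:=1-\eps+\frac km\,\eps^2\quad(k=1,\dots,m),
\ee
\be
P(\lambda):=\prod_{k=1}^m(\lambda-v_k),\qquad Q:=\frac{P'}m,\qquad
r(\lambda):=-\frac{Q(\lambda)}{P(\lambda)}=\frac1m\sum_{k=1}^m\frac1{v_k-\lambda}.
\ee
The zeros $\mu_1,\dots,\mu_{m-1}$ of $Q$ interlace with the $v_k$. We keep the old data, adjoin the $v_k$ to $\Lambda_0$ and the
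$\mu_j$ to $\Lambda_1$, and choose
\be
\Psi_{v_k}=e^{-2\pi\ri k/m},\qquad \Psi_{\mu_j}=1 .
\ee
Let $u^{(m)}$ be the rational map given by Theorem \ref{main}. By (\ref{F}), its function $F_0$ equals $Gr$. Taking residues and
using (\ref{norm}), we find
\be
w_{v_k}=\frac{G(v_k)}m,\qquad w_{\mu_j}=\frac{\gamma_j}{\rho(\mu_j)G(\mu_j)},\qquad
\gamma_j:=\frac1{r'(\mu_j)}=-\frac{P(\mu_j)}{Q'(\mu_j)}\in(0,\eps^4].
\label{weights}\ee
In particular,
\be
\sum_{s\ \new}\rho(s)w_s=O(\eps).
\label{small}\ee
Near the old points $(1-\lambda)r(\lambda)=1+O(\eps)$, so their masses change by $O(\eps)$.

\smallskip\noindent\emph{Step 2: convergence of the initial data.}
Write $\cK=\cK^\old\oplus\cK^\new$, where $\cK^\new=\C^m\oplus\C^{m-1}$ is spanned by the $p_{v_k}$ and the $p_{\mu_j}$. Introduce
\[
J_{kj}:=\frac{\sqrt{\gamma_j/m}}{\mu_j-v_k},\qquad \Theta:=\operatorname{diag}(e^{-2\pi\ri k/m}),\qquad
\mathbf a:=m^{-1/2}(1,\dots,1)^T .
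\]
The relations $r(\mu_j)=0$ and $\gamma_jr'(\mu_j)=1$, together with partial fractions, show that the columns of $J$ form an
orthonormal basis of $\mathbf a^\perp$. By (\ref{Css}) and (\ref{weights}),
\[
C(v_k,\mu_j)=\Bigl(\frac{\rho(v_k)G(v_k)}{\rho(\mu_j)G(\mu_j)}\Bigr)^{1/2}J_{kj},\qquad
C(\mu_j,v_k)=-\Bigl(\frac{G(v_k)}{G(\mu_j)}\Bigr)^{1/2}J_{kj}.
\]
Both $\rho$ and $G$ are constant on the cluster up to a factor $1+O(\eps)$. Hence the block of $\Gamma$ on $\cK^\new$ differs by
$O(\eps)$, in operator norm, from the contraction $L$ defined by
\[
L^*(h,h')=(-Jh',\,J^T\Theta h).
\]
On $\C^m$ we have $(L^*)^2=-(1-\mathbf a\mathbf a^T)\Theta$. The vectors $\Theta^j\mathbf a$, $0\leq j<m$, form an orthonormal basis.
The operator $(1-\mathbf a\mathbf a^T)\Theta$ maps each of them to the next, and the last to zero. Consequently $L^{2m+1}=0$.

By (\ref{Css}) and (\ref{small}), the block of $\Gamma^*$ from $\cK^\new$ to $\cK^\old$ has norm $O(\sqrt\eps)$. Altogether,
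\be
\Gamma=\Gamma_0+O(\sqrt\eps),\qquad \Gamma_0=\begin{pmatrix}\Gamma_\old&X\\0&L\end{pmatrix},\qquad\|X\|\leq1 .
\ee
The powers of $\Gamma_\old$ decay exponentially and $L^{2m+1}=0$. So the powers of $\Gamma_0$ are uniformly bounded, and
$\|\Gamma_0^{4m}\|\to0$ as $m\to\infty$. Since $\Gamma$ is a contraction, telescoping gives
$\|\Gamma^n-\Gamma_0^n\|\leq Cn\sqrt\eps$. In particular $\|\Gamma^{4m}\|\leq1/2$, whence $\|\Gamma^n\|\leq2\cdot2^{-n/4m}$.

By (\ref{gk}) and (\ref{small}), $g_i=g_i^\old+O(\sqrt\eps)$. Moreover, $\|\kappa\|\leq\sqrt2$, and the component of $\kappa$ in
$\cK^\old$ is $\kappa^\old+O(\eps)$. The subspace $\cK^\old$ is invariant under $\Gamma_0$. Thus (\ref{rec}) yields, for $n\geq1$,
\[
|\tau_i(n)-\tau_i^\old(n)|\leq C\min\bigl(n\sqrt\eps,\,2^{-n/4m}\bigr)\leq C\eps^{1/4}n^{1/2}2^{-n/8m}.
\]
For $n=0$ the difference is at most $\eps$. Using (\ref{tau}), we conclude that
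\be
\|u^{(m)}-u_\old\|_{C^\ell}\leq C\eps^{1/4}m^{\ell+3/2}=Cm^{-1/2}.
\ee

\smallskip\noindent\emph{Step 3: concentration.}
We have $t_m=2\pi/\eps^2$, so $t_mv_k=\vartheta+2\pi k/m$, with $\vartheta:=t_m(1-\eps)$. For the cycle at time $t_m$, therefore,
\be
\Sigma_0p_{v_k}=e^{\ri\vartheta}q_{v_k},\qquad \Sigma_1p_{\mu_j}=q_{\mu_j}.
\label{aligned}\ee
The function $\phi:=1/(\sqrt\rho\,G)$ is holomorphic near the closed disc $\Delta$ with centre $1-\eps$ and radius $\eps/2$. On
$\Delta$ it satisfies $c\leq|\phi|\leq C\eps^{-1/2}$. Define $h\in L^2(\nu_0)$ by
\[
h(v_k)=\frac{\phi(v_k)}{Q(v_k)},\qquad h=0\ \hbox{at the other atoms}.
\]
Since $|Q(v_k)|\leq\eps^{2(m-1)}$ and the total mass of the $v_k$ is bounded below,
\be
\|h\|\geq c\,\eps^{-2(m-1)},\qquad \la(1-T_0^2)h,h\ra\geq\tfrac\eps2\|h\|^2 .
\label{hlow}\ee
From (\ref{q}), (\ref{weights}) and (\ref{aligned}) we get
\[
e^{-\ri\vartheta}(\Sigma_0h)(y)=\sum_k\frac{\sqrt{\rho(v_k)}\,w_{v_k}h(v_k)}{y-v_k}
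=\sum_k\frac1{P'(v_k)(y-v_k)}=\frac1{P(y)} .
\]
Write this element of $L^2(\nu_1)$ as $h_1+h_2$, where $h_1$ is its restriction to the points $\mu_j$. The other atoms of $\nu_1$ are
at distance at least $\eps/2$ from the $v_k$, so $\|h_2\|\leq(2/\eps)^m$. The same formulae give
\[
(\Sigma_1h_1)(y)=\sum_j\frac{\sqrt{\rho(\mu_j)}\,w_{\mu_j}}{P(\mu_j)(y-\mu_j)}
=\sum_j\frac{\phi(\mu_j)}{Q'(\mu_j)(\mu_j-y)} .
\]
The atoms of $\nu_0$ inside $\Delta$ are the $v_k$. By the residue theorem, at every atom $y$ of $\nu_0$,
\be
(\Sigma_1h_1)(y)+h(y)=\frac1{2\pi\ri}\oint_{\partial\Delta}\frac{\phi(\lambda)\,d\lambda}{Q(\lambda)(\lambda-y)} .
\ee
On the contour $|Q(\lambda)|\geq(\eps/4)^{m-1}$ and $|\lambda-y|\geq\eps/4$, so the right side is at most $C(4/\eps)^m$ in modulus.
Now $Sh+e^{\ri\vartheta}h=e^{\ri\vartheta}(\Sigma_1h_1+h+\Sigma_1h_2)$, and $\Sigma_1$ is an isometry. With (\ref{hlow}) this gives
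\[
\frac{\|Sh+e^{\ri\vartheta}h\|}{\|h\|}\leq C\,4^m\eps^{m-2}\leq\eps^{m/2}.
\]
Lemma \ref{holder} then shows that $[u^{(m)}(t_m)]_\alpha\geq(\eps/2)^{1/2}\eps^{-\alpha m/2}$. This exceeds $e^m$ for large $m$.
\end{proof}

We can now answer question (b).

\begin{theorem}\label{turb}
Let $\Omega$ satisfy (\ref{Omega}). There is a dense $G_\delta$ subset of $C^\infty(\T;\Sph)$ whose elements give rise to global
smooth solutions of (\ref{HWM}) such that
\be
\limsup_{t\to\infty}\frac{[u(t)]_\alpha}{\Omega(t)}=\infty\quad\forall\alpha\in(0,1],\qquad
\liminf_{t\to\infty}\|u(t)-u(0)\|_{H^\sigma}=0\quad\forall\sigma\geq0 .
\ee
In particular, these solutions satisfy (\ref{growth}).
\end{theorem}

\begin{proof}
The space $C^\infty(\T;\Sph)$ is closed in a Fr\'echet space, so Baire's theorem applies to it. The rational maps are dense in it.
Indeed, a smooth curve omits some point of the sphere, and its stereographic projection from that point can be approximated by
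trigonometric polynomials. For $n\geq1$, consider the three sets of smooth initial data defined respectively by these conditions:
\begin{itemize}
\item[(i)] $u$ is a smooth solution on $[-n,n]$;
\item[(ii)] $[u(t)]_{1/n}>n\,\Omega(t)$ for some $t>n$;
\item[(iii)] $\|u(t)-u(0)\|_{H^n}<1/n$ for some $t>n$.
\end{itemize}
By Lemma \ref{stab}, a rational map in one of these sets is an interior point of it. By Remark \ref{quasi}, every rational map satisfies
(i) and (iii).

Any non-empty open set contains all smooth maps that are sufficiently $C^\ell$-close to some rational map, for some $\ell$. It therefore
contains the maps $u^{(m)}$ of Proposition \ref{cluster} for large $m$. These satisfy (ii), because $t_m$ is a power of $m$ times a constant,
and so (\ref{Omega}) implies $e^m/\Omega(t_m)\to\infty$.

Thus all the sets have dense interior, and the intersection of their interiors is the required $G_\delta$. To see this, note that
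$[u]_{1/n}\leq2[u]_\alpha$ whenever $1/n\leq\alpha$. Finally, for $\sigma>1/2$ the space $H^\sigma(\T)$ embeds into a H\"older space.
\end{proof}

\section{Discussion and outlook}

We have described the phase space of the periodic half-wave maps equation by two models, related by the bijection $\cR$. The equation is
posed in the first and becomes a uniform rotation in the second. The description is global: it covers multiple eigenvalues and maps of
infinite energy. It also shows that almost periodicity in the energy space coexists with generic unboundedness in every H\"older space.

Two features distinguish our case from that of \cite{FM}. The Hamiltonians considered there are non-degenerate, whereas here the angles
attached to $\Lambda_1$ are conserved. On the generic part of $\cM_N$, which has dimension $4N+2$, the flow is therefore confined to tori of
dimension $N$. Moreover, in \cite{FM} the boundary of the action domain is filled by smaller tori. Here, coalescing eigenvalues can lead to
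concentration, as Section 5 shows.

Some questions are left open. We have not proved an upper bound for the Sobolev norms. For a smooth map, Peller's description of the
Schatten class Hankel operators \cite{Pel} implies that only $t^{o(1)}$ eigenvalues satisfy $1-s^2>1/t$. This suggests that (\ref{Omega})
may be the exact range of possible rates. We have also not described the topology that $\cR$ induces on $\hat\cM$, which must account for
the passage from clusters to Blaschke products. Finally, for maps into Grassmannians of $\C^d$ one can take a $d$th root of the shift and
obtain $d$ rank-one constraints. It would be interesting to solve them, and to find the counterpart of $\hat\cM$ on the real line.

\appendix
\section{Stability of rational solutions}

We include this standard energy argument so as not to depend on a separate local existence theory.

\begin{lemma}\label{stab}
Let $u$ be a solution with rational initial value, and let $t_*>0$, $k\geq2$ and $\eta>0$. If $\tilde u(0)$ lies in a sufficiently small
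neighbourhood of $u(0)$ in $C^\infty(\T;\Sph)$, then $\tilde u$ is a smooth solution on $[-t_*,t_*]$, and
$\|\tilde u(t)-u(t)\|_{H^k}\leq\eta$ on this interval.
\end{lemma}

\begin{proof}
The operator $f\mapsto u\times f$ is antisymmetric and $|D|$ is symmetric, so
\[
2\la u\times|D|f,f\ra=\la u\times|D|f-|D|(u\times f),f\ra .
\]
The commutator on the right has norm at most $\sum_n|n||\hat u_n|\leq C\|u\|_{H^2}$ on $L^2$. We apply this with $f=\partial_x^ju$, and
bound the other terms in $\partial_x^j(u\times|D|u)$ by the Gagliardo--Nirenberg inequalities. For every smooth solution and $j\geq2$ we obtain
\be
\Bigl|\frac d{dt}\|u\|_{H^j}^2\Bigr|\leq C_j\|u\|_{H^2}\|u\|_{H^j}^2 .
\label{A1}\ee
The difference $f=\tilde u-u$ of two smooth solutions satisfies $\partial_tf=u\times|D|f+f\times|D|\tilde u$. The last term is orthogonal to $f$, so
\be
\Bigl|\frac d{dt}\|f\|_{L^2}^2\Bigr|\leq C\|u\|_{H^2}\|f\|_{L^2}^2 .
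\label{A2}\ee

Suppose first that $\tilde u(0)$ is rational, so that $\tilde u$ is smooth by Remark \ref{quasi}. Consider a subinterval of $[-t_*,t_*]$ that
contains $0$ and on which $\|f\|_{H^2}\leq1$. There, (\ref{A1}) and (\ref{A2}) give
\[
\|\tilde u(t)\|_{H^j}\leq C_j\|\tilde u(0)\|_{H^j}\quad(j\geq2),\qquad \|f(t)\|_{L^2}\leq C\|f(0)\|_{L^2},
\]
with constants depending only on $u$, $t_*$ and $j$. If $f(0)$ is small in $H^{k+1}$, interpolation between $L^2$ and $H^{k+1}$ yields
$\|f(t)\|_{H^k}\leq\min(\eta,1/2)$. By continuity, all these bounds hold on the whole of $[-t_*,t_*]$.

A general smooth $\tilde u(0)$ is a $C^\infty$ limit of rational maps. By Remark \ref{cont}, the Fourier coefficients of the corresponding
solutions converge to those of $\tilde u(t)$, and the bounds pass to the limit. Hence $\tilde u$ is bounded in every $H^j$ on $[-t_*,t_*]$, and
by Proposition \ref{solves} it is a smooth solution there.
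\end{proof}

\end{document}
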